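\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbG}{\mathbb G}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
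\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Diffusive growth of R\'enyi entropies]
{The diffusive growth of the R\'enyi entropies in a charge conserving random quantum circuit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a chain of qubits evolving under a brickwork circuit of Haar random gates that conserve the total charge. Rakovszky, Pollmann and von Keyserlingk conjectured that its R\'enyi entanglement entropies of index $\alpha>1$ grow like $\sqrt t$. An upper bound of order $\sqrt{t\log t}$ was known for a particular ensemble of initial states. We prove the conjecture for this circuit and for product initial states of homogeneous density in $(0,1)$. Almost surely, at all large times, the entropy lies between two constant multiples of $\frac{\alpha}{\alpha-1}\sqrt t$, with constants independent of $\alpha$. The von Neumann entropy is at least of order $t/\log t$. The lower bounds come from a Nash inequality and a Dirichlet form estimate for two copies of the circuit. The upper bound comes from a supermartingale built on the largest Schmidt coefficient.
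\end{abstract}

\maketitle

\section{Introduction}

Circuits of independent random gates have become the standard model for the production of entanglement by local chaotic quantum dynamics \cite{NRVH}. If the gates are Haar distributed on the whole unitary group, the mean purity of a half chain is the partition function of a single random walk, and it decays exponentially \cite{NVH,KRPS}. All the R\'enyi entropies $S_\alpha(t)$ then grow linearly in time.

This computation does not survive the addition of a conservation law. The simplest model that has one is the circuit of charge conserving gates introduced in \cite{KVH,RPK18}. Its averaged dynamics is a symmetric exclusion process, so the charge diffuses. The purity, however, is quartic in the wave function. Its mean is governed by a transfer matrix that has six states per site and some negative entries, and no exact solution is known.

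Rakovszky, Pollmann and von Keyserlingk \cite{RPK19} observed numerically that in this model $S_2(t)$ grows like $\sqrt t$. They conjectured the same law for every $\alpha>1$, whereas the von Neumann entropy $S_1(t)$ should remain ballistic. In their explanation, a few large eigenvalues of the reduced density matrix are produced by rare histories, in which the sites next to the cut stay empty. Further non-rigorous arguments can be found in \cite{ZL} and, for Brownian circuits, in \cite{LM}. The role of the local dimension is discussed in \cite{Z}.

The closest rigorous result is due to Huang \cite{H19,H20}. For an initial state chosen at random from the $\sigma^x$ product basis, and for any circuit with diffusive transport, he proved that $S_\alpha(t)\le C\frac{\alpha}{\alpha-1}\sqrt{t\log t}$ with high probability. As far as we know, no lower bound growing like a power of $t$ has been proved for the infinite chain. Diffusive growth of entanglement has also been studied in two non-interacting models, where the dynamics reduces to that of one particle: linear optical networks \cite{SIWGG} and, by macroscopic fluctuation theory, the quantum exclusion process \cite{M}. For the interacting circuit, the papers \cite{HFCL,Y} concern the convergence of a finite chain to a unitary design.

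In this article we determine the order of growth for every $\alpha>1$. For homogeneous product initial states of the infinite chain we show that almost surely, for all large $t$ and all $\alpha\in[1,\infty]$,
\[
c\min\Big\{\frac{\alpha}{\alpha-1}\sqrt t,\ \frac{t}{\log t}\Big\}
\le S_\alpha(t)\le
C\min\Big\{\frac{\alpha}{\alpha-1}\sqrt t,\ t\Big\}.
\]
This follows from two facts about the reduced density matrix. Its $e^{ct/\log t}$ largest eigenvalues have total weight at most $e^{-c\sqrt t}$ (Theorem \ref{thm:bulk}), while the largest one alone has weight at least $e^{-C\sqrt t}$ (Theorem \ref{thm:edge}). We also treat finite chains, at all times.

As in \cite{RPK19}, we write the wave function as a sum over histories of the charge. The contribution of atypical histories is measured exactly by the exclusion process. For the remaining ones we bound the fourth moment using only the Dirichlet form of the transfer matrix, so that the signs of its entries play no role. This step is close in spirit to the superexponential estimate of \cite{KOV}. A direct $\ell^2$ estimate loses a factor exponential in the width $t$ of the light cone. A Nash inequality reduces the loss to $e^{C\sqrt t}$. For the upper bound on the entropy, the difficulty noted in \cite{RPK19} is that the rare histories could be cancelled by the other ones. We exclude this by estimating a negative moment.

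We treat only qubits in one dimension. We do not prove that $S_\alpha(t)/\sqrt t$ converges, and for $\alpha=1$ our lower bound misses the expected linear growth by a logarithmic factor.

\subsection*{Organization of the paper}
Section \ref{sec:model} contains the model and the results. In Section \ref{sec:strategy} we reduce Theorem \ref{thm:bulk} to an estimate for typical histories, Theorem \ref{thm:typical}. Section \ref{sec:aux} describes the dynamics of two copies and its Dirichlet form. Theorem \ref{thm:typical} is proved in Sections \ref{sec:typical} and \ref{sec:nash}, and Theorem \ref{thm:edge} in Section \ref{sec:edge}. The estimates for the exclusion process are collected in Appendix \ref{app:sep}. Appendix \ref{app:cor} deduces the bounds on the entropies from those on the eigenvalues.

\section{Preliminaries and formulation of the results}\label{sec:model}

\subsection{Charge conserving circuit}
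Let $\La=\{-N+1,\dots,N\}$, with halves $\La_-=\{-N+1,\dots,0\}$ and $\La_+=\{1,\dots,N\}$. A configuration is an element $\eta\in\Omega=\{0,1\}^\La$, and $\eta(I)=\sum_{x\in I}\eta_x$ is its charge in $I$. Wave functions belong to $\ell^2(\Omega)$, whose standard basis is denoted by $(e_\eta)$. A function on $\Omega$ is identified with the operator of multiplication by it. We write $\tau_{x,y}$ for the exchange of the sites $x,y$, and $\tau_x=\tau_{x,x+1}$.

A \emph{gate} on the bond $\{x,x+1\}$ is a unitary $u=u_0\oplus u_1\oplus u_2$ acting on these two sites. The block $u_q$ acts on the subspace of charge $q$, and the three blocks are independent and Haar distributed on $U(1)$, $U(2)$, $U(1)$. The \emph{layer} $s\ge1$ consists of the bonds $\{x,x+1\}\subset\La$ with $x\equiv s \pmod 2$. We denote by $U_s$ a product of gates on these bonds, all the gates being independent, and let
\[
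\psi_t=U_t\cdots U_1\psi_0 .
\]

\subsection{Entanglement spectrum and R\'enyi entropies}
A vector $\chi\in\ell^2(\Omega)$ can be viewed as a matrix, with rows and columns indexed by the configurations on $\La_-$ and $\La_+$. We denote by $\|\chi\|_p$ its Schatten norms. Thus $\|\chi\|=\|\chi\|_2$ is the usual norm and $\|\chi\|_\infty$ is the largest singular value.

Let $\la_1(t)\ge\la_2(t)\ge\dots$ be the squared singular values of $\psi_t$, completed by zeros. They are the eigenvalues of the reduced density matrix of $\La_-$. The R\'enyi entropies are
\[
S_\alpha(t)=\frac1{1-\alpha}\log\sum_j\la_j(t)^\alpha,\qquad 1<\alpha<\infty,
\]
with the limiting cases $S_1=-\sum_j\la_j\log\la_j$ and $S_\infty=-\log\la_1$.

A gate on $\{0,1\}$ multiplies the rank by at most $4$, and the other gates preserve the singular values. For a product initial state, therefore,
\begin{equation}\label{eq:rank}
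\operatorname{rank}\psi_t\le\min\{4^t,2^N\}.
\end{equation}
The gates outside the past light cone of the bond $\{0,1\}$ can be commuted to the end of the circuit. Hence the numbers $\la_j(t)$ are the same for all $N\ge t$. This defines them for the infinite chain, $N=\infty$.

\subsection{The distribution of the initial state}
\begin{assumption}\label{ass}
We have $\psi_0=\bigotimes_{x\in\La}\psi^x$, where $(\psi^x)_{x\in\bbZ}$ are independent random unit vectors of $\ell^2(\{0,1\})$, independent of the gates. There exist $\rho\in(0,1)$ and $K\ge0$ such that $p_x:=\E|\psi^x(1)|^2$ satisfies
\begin{equation}\label{eq:hom}
\Big|\sum_{x\in I}(p_x-\rho)\Big|\le K\sqrt{|I|}\qquad\text{for every finite interval } I.
\end{equation}
\end{assumption}

\begin{remark}
The vectors $\psi^x$ may be deterministic. The assumption holds for every periodic product state, in particular for the N\'eel state, except the empty and the full states, which never become entangled. It also holds for the Haar random product states used in \cite{RPK19} and for the ensemble of \cite{H19}.
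\end{remark}

Unless stated otherwise, $c,C,c_1,C_1,\dots$ are positive constants that depend only on $\rho$ and $K$. The values of $c,C$ may change from line to line.

\subsection{Statements of the main results}
Let $1\le N\le\infty$ and $t\ge1$, and set
\[
T=\min\{t,N^2\},\qquad R=\min\{T/\log T,\ N\}.
\]
Throughout, Assumption \ref{ass} is in force and $T\ge3$. The first theorem says that the large eigenvalues carry little weight.

\begin{theorem}\label{thm:bulk}
There exist $c,C>0$ such that
\[
\E\sum_{j\le e^{cR}}\la_j(t)\le Ce^{-c\sqrt T}.
\]
\end{theorem}

The second one shows that the order $\sqrt T$ of the exponent is already attained by the largest eigenvalue.

\begin{theorem}\label{thm:edge}
There exist $c,C>0$ such that
\[
\bbP\big[\la_1(t)<e^{-C\sqrt T}\big]\le Ce^{-cT^{1/4}}.
\]
\end{theorem}

Write $\alpha'=\alpha/(\alpha-1)$, with $1'=\infty$ and $\infty'=1$. Together, the two theorems give the following.

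\begin{corollary}\label{cor}
There exist $c,C>0$ such that, with probability at least $1-Ce^{-cT^{1/4}}$,
\begin{equation}\label{eq:cor}
c\min\Big\{\alpha'\sqrt t,\frac t{\log t},N\Big\}\le S_\alpha(t)\le C\min\{\alpha'\sqrt t,t,N\}
\quad\text{for all }\alpha\in[1,\infty].
\end{equation}
If $N=\infty$, then almost surely \eqref{eq:cor} holds for all large $t$. Moreover, the mean purity satisfies
\begin{equation}\label{eq:purity}
e^{-C\sqrt T}\le\E\, e^{-S_2(t)}\le Ce^{-c\sqrt T}.
\end{equation}
\end{corollary}

In a finite chain, $S_\alpha$ with fixed $\alpha>1$ thus needs a time of order $N^2$ to reach order $N$, whereas $S_1$ does so within a time of order $N\log N$.

\section{Strategy of the proof}\label{sec:strategy}

By the light cone property we may assume that $N\le t$. Then
\begin{equation}\label{eq:range}
\sqrt T\le N\le T,\qquad \sqrt T\le R .
\end{equation}
It suffices to prove both theorems for $T$ larger than a threshold. The threshold may depend on $\rho$, $K$ and on the parameters $\theta,\beta,\eps$ introduced below.

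\subsection{Link between the circuit and the exclusion process}
Let $(\eta^s)_{s\ge0}$ be the following Markov chain on $\Omega$. The variables $\eta_x^0$ are independent, with means $p_x$. At step $s$ the two sites of each bond of the layer $s$ are exchanged with probability $1/2$, independently. For a function $h$ on $\Omega$ and a gate $u$ on $\{x,x+1\}$, Schur's lemma gives
\begin{equation}\label{eq:onecopy}
\E[u^*hu]=\mathsf E_xh,\qquad\text{where }\ \mathsf E_xh:=\tfrac12(h+h\circ\tau_x).
\end{equation}
Consequently $\E|\psi_s(\eta)|^2=\bbP[\eta^s=\eta]$.

We divide the last part of the circuit into $2n$ periods of two layers:
\[
n=\lfloor T/4\rfloor,\qquad s_j=t-4n+2j,\qquad V_j=U_{s_j}U_{s_j-1}.
\]
A \emph{history} is a sequence $\gamma=(\gamma_0,\dots,\gamma_{2n})$ of configurations. For a function $\Phi$ of the history, let
\[
\psi[\Phi]=\sum_\gamma\Phi(\gamma)\,\psi_{s_0}(\gamma_0)\prod_{j=1}^{2n}V_j(\gamma_j,\gamma_{j-1})\;e_{\gamma_{2n}} .
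\]
In particular $\psi[1]=\psi_t$.

\begin{lemma}\label{lem:hist}
We have $\E\|\psi[\Phi]\|^2=\E|\Phi(\eta^{s_0},\dots,\eta^{s_{2n}})|^2$.
\end{lemma}

\begin{proof}
Expand the square. Histories with different final configurations give orthogonal vectors. Every site belongs to a gate of $V_j$, so the law of $V_j$ is invariant under right multiplication by $\exp(i\sum_x\vartheta_x\eta_x)$, for any real $\vartheta_x$. Hence the cross term of two histories that differ at the index $j-1$ has mean zero. The diagonal terms are computed from \eqref{eq:onecopy} and independence.
\end{proof}

\subsection{Typical histories}
Put $\delta=\frac12\min\{\rho,1-\rho\}$. An interval $I$ is \emph{regular} for $\eta$ if $|\eta(I)-\rho|I||\le\delta|I|$. It then contains at least $\delta|I|$ particles and at least $\delta|I|$ holes.

For an integer $1\le\ell\le N$, let $\cP_\ell$ be the partition of $\La$ into $\lfloor2N/\ell\rfloor\ge2$ consecutive intervals, called \emph{blocks}. All of them have length $\ell$, except the last, whose length lies in $[\ell,2\ell)$. Set
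\[
J_\ell(\eta)=\sum_{B\in\cP_\ell}\frac{(\eta(B)-\rho|B|)^2}{|B|}.
\]
Given $\theta,\eps\in(0,1)$ and $\beta\ge1$, define
\[
L=\big\lceil\max\{\beta\log T,\ T/N\}\big\rceil,\qquad M=\eps\sqrt T .
\]
For large $T$ we have
\begin{equation}\label{eq:L}
2\le L\le\min\{N,2\sqrt T\},\qquad \frac R{2\beta}\le\frac TL\le N,\qquad M\ge\log T .
\end{equation}

\begin{definition}[Typical histories]
Let
\begin{align*}
\cA&=\big\{\eta:\ J_\ell(\eta)\le4(K^2+1)(N/\ell+M)\ \text{ for all }1\le\ell\le N\big\},\\
\cG&=\big\{\eta:\ \text{every block of }\cP_L\text{ is regular}\big\}.
\end{align*}
The set $\cH$ consists of the histories such that $\gamma_j\in\cA$ for all $j\le n$, and $\gamma_j\notin\cG$ for at most $\theta n$ indices $j>n$.
\end{definition}

The following classical estimate is proved in Appendix \ref{app:sep}.

\begin{proposition}\label{prop:sep}
For every $\theta$ there exists $\beta(\theta)$ with the following property. For $\beta\ge\beta(\theta)$ and any $\eps$, there exists $c=c(\rho,K,\theta,\eps)>0$ such that, for large $T$,
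\[
\bbP\big[(\eta^{s_0},\dots,\eta^{s_{2n}})\notin\cH\big]\le e^{-c\sqrt T}.
\]
\end{proposition}

The main step is to show that the sum over the typical histories is strongly entangled.

\begin{theorem}\label{thm:typical}
There exist $\theta$ and $\beta_0$ with the following property. For every $\beta\ge\beta_0$ one can choose $\eps$ and $c=c(\rho,K,\beta)>0$ so that, for large $T$,
\[
\E\|\psi[\one_\cH]\|_4^4\le e^{-cR}.
\]
\end{theorem}

These two statements imply Theorem \ref{thm:bulk}. Fix $\theta$, then $\beta$, then $\eps$, so that both apply, and write $\phi=\psi[\one_\cH]$. Let $\Pi$ be the projection on the first $r$ left singular vectors of $\psi_t$. By H\"older's inequality,
\[
\Big(\sum_{j\le r}\la_j(t)\Big)^{1/2}=\|\Pi\psi_t\|\le\|\psi[\one_{\cH^c}]\|+r^{1/4}\|\phi\|_4 .
\]
By Lemma \ref{lem:hist}, the mean square of the right hand side is at most $2e^{-c\sqrt T}+2(re^{-cR})^{1/2}$. It remains to take $r=\lfloor e^{cR/2}\rfloor$ and to use $R\ge\sqrt T$.

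\section{Auxiliaries}\label{sec:aux}

\subsection{Dynamics of two copies}
We use the six state description of the averaged two-copy dynamics, see \cite{RPK18,HFCL}. An operator on $\ell^2(\Omega)^{\otimes2}$ has entries indexed by $(\eta,\xi;\eta',\xi')$. We keep only those for which $\eta_x+\xi_x=\eta_x'+\xi'_x$ at every site. The possible values of $(\eta_x\xi_x;\eta'_x\xi'_x)$ are then the six \emph{letters}
\begin{gather*}
0=(00;00),\qquad a=(10;10),\qquad b=(10;01),\\
1=(11;11),\qquad \bar a=(01;01),\qquad \bar b=(01;10).
\end{gather*}
The letters $a,\bar a$ are \emph{of type $a$}, and $b,\bar b$ are \emph{of type $b$}. Let $\Sigma$ be the set of words $\sigma=(\sigma_x)_{x\in\La}$. We identify $\ell^2(\Sigma)$ with the space of operators supported on these entries, equipped with the Hilbert--Schmidt norm.

An interval is \emph{mixed} for $\sigma$ if it contains letters of both types. It is \emph{regular} for $\sigma$ if it is regular for the first component $\eta$ of $\sigma$.

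For $\Delta\subset\La$, let $\Sigma_\Delta$ be the set of words with no letter of type $a$ in $\Delta$ and no letter of type $b$ outside $\Delta$. Such a word is determined by $(\eta,\xi)$, which is arbitrary: the pair $(\eta',\xi')$ is obtained by exchanging $\eta$ and $\xi$ on $\Delta$. Thus $\mathsf F_\pm:=\one_{\Sigma_{\La_\pm}}$ is the operator that exchanges the two copies of $\La_\pm$.

Let $\nu$ be the Bernoulli product measure of density $\rho$, and $\pi(\sigma)=\nu(\eta)\nu(\xi)$. To a bounded random vector $\chi\in\ell^2(\Omega)$ we associate
\[
\Gamma_\chi(\sigma)=\E\big[\chi(\eta)\chi(\xi)\overline{\chi(\eta')\chi(\xi')}\big],\qquad g_\chi=\pi^{-1/2}\Gamma_\chi .
\]
Expanding $\Tr(\chi\chi^*)^2$ we find
\begin{equation}\label{eq:pairing}
\E\|\chi\|_4^4=\langle v_0,g_\chi\rangle,\qquad\text{where }\ v_0=\pi^{1/2}\mathsf F_-,\quad \|v_0\|=1 .
\end{equation}

For a gate $u$ on $\{x,x+1\}$, the map $P_xX=\E[u^{\otimes2}X(u^*)^{\otimes2}]$ is the orthogonal projection on the commutant of the operators $u^{\otimes2}$. The restriction to $\Sigma$ is an average over conjugations by one-site phases, so it commutes with $P_x$. Multiplication by $\pi$ also commutes with $P_x$, since $\nu$ is a function of the total charge. Let $\cT$ be the ordered product of the $P_x$ over the two layers of a period. Then
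\begin{equation}\label{eq:transfer}
g_{V_j\chi}=\cT g_\chi\qquad\text{if $\chi$ is independent of $V_j$.}
\end{equation}

Let $\Pi_q$ be the projection on charge $q$ on two sites. The three blocks of a gate are independent, so by Schur--Weyl duality the commutant on two sites is spanned by the operators $\Pi_q\otimes\Pi_{q'}$ and their products with the exchange of the copies. These are the indicators of the two-letter words in $\{0,1,a,\bar a\}$, respectively in $\{0,1,b,\bar b\}$, for which $\eta$ and $\xi$ have charges $q$ and $q'$. Each such indicator $v$ is symmetric, vanishes on the mixed pairs, and satisfies $v(01)=v(a\bar a)+v(b\bar b)$. These are the only properties of the range of $P_x$ that we shall use.

\subsection{Preliminary estimates on the Dirichlet form}
For $v\in\ell^2(\Sigma)$ and an interval $I$, define
\[
\cD_x(v)=\|(1-P_x)v\|^2,\qquad \cD_I(v)=\sum_{\{x,x+1\}\subset I}\cD_x(v),\qquad \cD=\cD_\La .
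\]
For $x\ne y$ and a word $\zeta$ on $\La\setminus\{x,y\}$, let
\[
Q_{x,y}v(\zeta)=v(01\zeta)-v(a\bar a\zeta)-v(b\bar b\zeta),
\]
where the two displayed letters are placed at $x$ and $y$. The operators $v\mapsto v-v\circ\tau_x$, $v\mapsto v\one_{\{\{x,x+1\}\text{ mixed}\}}$ and $Q_{x,x+1}$ vanish on the range of $P_x$. Hence
\begin{equation}\label{eq:local}
\|v-v\circ\tau_x\|^2+\|v\one_{\{\{x,x+1\}\text{ mixed}\}}\|^2+\|Q_{x,x+1}v\|^2\le8\cD_x(v).
\end{equation}

\begin{lemma}\label{lem:move}
For distinct sites $x,y$ of an interval $I$,
\[
\|v-v\circ\tau_{x,y}\|^2+\|Q_{x,y}v\|^2\le C|I|\cD_I(v).
\]
\end{lemma}

\begin{proof}
This is the usual moving particle argument. Write $\tau_{x,y}$ as a product of adjacent transpositions in which each bond of $I$ occurs at most twice. The bound on the first term follows from \eqref{eq:local} and the triangle and Cauchy--Schwarz inequalities. Next, $\|Q_{x,y}v\|=\|Q_{w,w+1}v'\|$, where $\{w,w+1\}\subset I$ and $v'$ is obtained from $v$ by at most two transpositions of sites of $I$. This is at most $\|Q_{w,w+1}v\|+\sqrt3\|v-v'\|$.
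\end{proof}

The next statement is the detectability lemma, in the form given in \cite{AAV}. We recall its short proof.

\begin{lemma}\label{lem:DL}
We have $\cD(\cT v)\le4(\|v\|^2-\|\cT v\|^2)$. The same holds with $\cT^*$ in place of $\cT$.
\end{lemma}

\begin{proof}
Let $w_0$ be the image of $v$ under the first layer, and $w_k$ its image after $k$ projections of the second layer. Then $\sum_k\|w_k-w_{k-1}\|^2\le\|v\|^2-\|\cT v\|^2$. For a bond of the second layer, $\cD_x(\cT v)=0$. For a bond of the first layer, $(1-P_x)w_0=0$. The norm $\|(1-P_x)w_k\|$ can increase only if the $k$-th bond meets $\{x,x+1\}$, and then by at most $\|w_k-w_{k-1}\|$. Each bond meets at most two others, and the claim follows.
\end{proof}

\subsection{Estimates on a regular interval}
Let $d_I(\sigma)$ be the number of sites $x\in I$ with $\sigma_x\notin\{0,1\}$. In the following estimate it is essential that the factor in front of $\cD_I$ is $|I|$, and not $|I|^2$.

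\begin{proposition}\label{prop:block}
Let $\kappa=\delta/20$. For every unit vector $v\in\ell^2(\Sigma)$ and every interval $I$, the probability measure $\mu=|v|^2$ satisfies
\[
\mu[I\text{ regular},\ d_I\le\kappa|I|]+\mu[I\text{ regular and mixed}]\le C|I|\cD_I(v)+Ce^{-c|I|}.
\]
\end{proposition}

\begin{proof}
Write $\ell=|I|$. We may assume that $\kappa\ell\ge1$.

\emph{Step 1.} Let $\mu_k=\mu[I\text{ regular},\ d_I=k]$, and take $k\le2\kappa\ell$. A word contributing to $\mu_k$ has in $I$ at least $\delta\ell/2$ letters $0$ and at least $\delta\ell/2$ letters $1$. We have
\[
|v(01\zeta)|^2\le3|Q_{x,y}v(\zeta)|^2+3|v(a\bar a\zeta)|^2+3|v(b\bar b\zeta)|^2 .
\]
Replacing $01$ by $a\bar a$ or $b\bar b$ preserves $\eta(I)$ and increases $d_I$ by two. Sum over $x\neq y$ in $I$ and over those $\zeta$ for which $01\zeta$ contributes to $\mu_k$. We obtain
\[
(\delta\ell/2)^2\mu_k\le3\ell^2r_k+3(k+2)^2\mu_{k+2},
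\]
where $r_k=\ell^{-2}\sum_{x\ne y}\|\one_{\{d_I=k\}}Q_{x,y}v\|^2$. By Lemma \ref{lem:move}, $\sum_kr_k\le C\ell\cD_I(v)$. Since $k+2\le\delta\ell/5$, we get $\mu_k\le Cr_k+\frac12\mu_{k+2}$. Thus
\[
\sum_{k\le j}\mu_k\le C\ell\cD_I(v)+\frac12\sum_{k\le j+2}\mu_k,\qquad j\le2\kappa\ell .
\]
Iterating $\lfloor\kappa\ell/2\rfloor$ times from $j=\lfloor\kappa\ell\rfloor$ bounds the first probability in the statement.

\emph{Step 2.} Fix $y\in I$. For $w\ge y$ let $\sigma^{y\to w}$ be the word obtained by moving the letter at $y$ to $w$ by adjacent transpositions. The map $\sigma\mapsto\sigma^{y\to w}$ is a bijection of $\Sigma$. Set
\[
f_w(\sigma)=|v(\sigma)-v(\tau_w\sigma)|+|v(\sigma)|\one_{\{\{w,w+1\}\text{ mixed}\}} .
\]
Suppose that $\sigma_y\notin\{0,1\}$ and that $I$ contains a letter of the other type to the right of $y$. Moving $\sigma_y$ until it is adjacent to that letter, we see that
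\[
|v(\sigma)|\le\sum_{y\le w<\max I}f_w(\sigma^{y\to w}).
\]
By \eqref{eq:local}, the squared $\ell^2$ norm of the right hand side is at most $C\ell\cD_I(v)$. The same argument applies on the left of $y$. Hence $\mu[I\text{ mixed},\ \sigma_y\notin\{0,1\}]\le C\ell\cD_I(v)$. Averaging over $y\in I$ gives
\[
\kappa\,\mu[I\text{ mixed},\ d_I>\kappa\ell]\le C\ell\cD_I(v).
\]
Together with Step 1, this bounds the second probability.
\end{proof}

\section{Proof of Theorem \ref{thm:typical}}\label{sec:typical}

\subsection{Two intermediate steps and the conclusion}
Define
\[
\phi_0=\one_\cA\psi_{s_0},\qquad \phi_j=\one_\cA V_j\phi_{j-1},\quad 1\le j\le n .
\]
For a complex number $z$, let $G_z=\one_\cG+z\one_{\cG^c}$ and
\[
\phi(z)=G_zV_{2n}\cdots G_zV_{n+1}\phi_n=:\sum_{k=0}^nz^k\phi^{(k)} .
\]
Then $\psi[\one_\cH]=\sum_{k\le\theta n}\phi^{(k)}$. Let $\bbG_z$ be the multiplication by $G_z(\eta)G_z(\xi)\overline{G_z(\eta')G_z(\xi')}$ on $\ell^2(\Sigma)$. By \eqref{eq:pairing} and \eqref{eq:transfer},
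\begin{equation}\label{eq:CS}
\E\|\phi(z)\|_4^4=\langle v_n,g_{\phi_n}\rangle\le\|v_n\|\,\|g_{\phi_n}\|,\qquad v_j:=(\cT^*\bbG_z^*)^jv_0 .
\end{equation}
We estimate the two factors separately. In both statements $T$ is large, and the constants do not depend on $\theta,\beta,\eps$.

\begin{proposition}\label{prop:decay}
There exist $c_1\in(0,1)$, $C$ and $\beta_0$ such that, for $\beta\ge\beta_0$ and $|z|=e^{-1/L}$,
\[
\|v_n\|\le Ce^{-c_1T/L}.
\]
\end{proposition}

\begin{proposition}\label{prop:smooth}
There exists $C$ such that $\|g_{\phi_n}\|\le\exp\{C(N/\sqrt T+M)\}$.
\end{proposition}

Let us deduce Theorem \ref{thm:typical}. The quantity $(\E\|\cdot\|_4^4)^{1/4}$ is a norm. Express each $\phi^{(k)}$, $k\le\theta n$, by Cauchy's formula on the circle $|z|=e^{-1/L}$. This gives
\[
\E\|\psi[\one_\cH]\|_4^4\le T^4e^{\theta T/L}\max_{|z|=e^{-1/L}}\E\|\phi(z)\|_4^4 .
\]
Choose $\theta=c_1/2$. By \eqref{eq:CS}, the two propositions, \eqref{eq:range} and \eqref{eq:L}, the right hand side is at most
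\[
CT^4\exp\Big\{-\frac{c_1R}{4\beta}+\frac{CN}{\sqrt T}+C\eps R\Big\}.
\]
By \eqref{eq:range}, both $\log T$ and $N/\sqrt T$ are $o(R)$ as $T\to\infty$, uniformly in $N$. The theorem follows if $\eps$ is small enough. \qed

\subsection{Proof of Proposition \ref{prop:decay}}
We first show that $v_j$ has almost no mass on the words in which one of the two types is absent. Let $\varrho=\rho^2+(1-\rho)^2<1$.

\begin{lemma}\label{lem:both}
For $|z|\le1$ and $j\le n$ we have $\|v_j\one_{\{\La\text{ not mixed}\}}\|^2\le2\varrho^N$.
\end{lemma}

\begin{proof}
Write $v_j=\pi^{1/2}X$, where
\[
X=\E\big[(Y^*)^{\otimes2}\,\mathsf F_-\,Y^{\otimes2}\big],\qquad Y=G_zV_{2n}\cdots G_zV_{2n-j+1}.
\]
The operator $Y$ is a contraction that commutes with $\nu$, so $Y\nu Y^*\le\nu$. Let $r_\eta$ be the partial trace over $\La_+$ of $|Ye_\eta\rangle\langle Ye_\eta|$. Then $0\le\sum_\eta\nu(\eta)r_\eta\le\nu_-$, where $\nu_-$ is the marginal of $\nu$ on $\La_-$.

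A word without letters of type $b$ has the form $(\eta,\xi;\eta,\xi)$, and the corresponding entry of $X$ is $\E\Tr(r_\eta r_\xi)\in[0,1]$. The contribution of these words to $\|v_j\|^2$ is therefore at most
\[
\sum_{\eta,\xi}\nu(\eta)\nu(\xi)\,\E\Tr(r_\eta r_\xi)=\E\Tr\Big(\sum_\eta\nu(\eta)r_\eta\Big)^2\le\Tr\nu_-^2=\varrho^N .
\]
A word without letters of type $a$ has the form $(\eta,\xi;\xi,\eta)$. The product of $\mathsf F_-$ with the full exchange of the copies is $\mathsf F_+$. Hence the same argument applies, with the two halves interchanged.
\end{proof}

Consider now a word for which $\eta\in\cG$ and $\La$ is mixed. Either some block $B\in\cP_L$ has $d_B=0$, or some union of two adjacent blocks is mixed. All these intervals are regular, so Proposition \ref{prop:block} gives, for any $v\in\ell^2(\Sigma)$,
\[
\|v\one_{\{\eta\in\cG,\ \La\text{ mixed}\}}\|^2\le CL\cD(v)+CNe^{-cL}\|v\|^2 .
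\]
Choose $\beta_0$ so that $CNe^{-cL}\le1/2$. This is possible because $N\le T$.

The sequence $m_j=\|v_j\|^2$ is non-increasing, and $m_0=1$. Lemma \ref{lem:DL} gives $\cD(v_j)\le4(m_{j-1}-m_j)$. Moreover $|\bbG_z|^2\le e^{-2/L}\le1-1/L$ when $\eta\notin\cG$, whence
\[
\|v_j\one_{\{\eta\notin\cG\}}\|^2\le L(m_j-m_{j+1}).
\]
Adding the contributions of the three classes of words, we get
\[
m_{j+1}\le m_j\le CL(m_{j-1}-m_{j+1})+4\varrho^N,\qquad1\le j<n .
\]
It follows that $m_n\le(1+1/(CL))^{-\lfloor n/2\rfloor}+4\varrho^N$. Since $N\ge T/L$, the proposition is proved. \qed

\section{Proof of Proposition \ref{prop:smooth}}\label{sec:nash}

\subsection{Reduction to a Nash inequality}
We follow Nash's method \cite{Nash}, applied to the logarithm of the norm. The inequality that we need is the following.

\begin{proposition}\label{prop:nash}
Let $1\le\ell\le N$ and $J\ge0$. Let $\chi$ be a random vector with $\|\chi\|\le1$, supported in $\{J_\ell\le J\}$, and such that $g=g_\chi\ne0$. Put $v=g/\|g\|$. Then
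\[
\log\|g\|^2\le C(\Xi+\log N),\qquad\text{where }\ \Xi=\ell^2\cD(v)+N/\ell+J .
\]
\end{proposition}

Let us show how this implies Proposition \ref{prop:smooth}. We may assume that $g_{\phi_n}\neq0$. The vector $g_{\phi_j}$ is obtained from $\tilde g_j:=\cT g_{\phi_{j-1}}=g_{V_j\phi_{j-1}}$ by multiplication by an indicator. Set
\[
y_j=\log\|g_{\phi_j}\|^2,\qquad d_j=y_{j-1}-y_j\ge0,\qquad E_j=\cD(\tilde g_j)/\|\tilde g_j\|^2\le2N .
\]
Lemma \ref{lem:DL} gives $E_j\le4(e^{d_j}-1)$.

Two layers change the charge of an interval by at most $4$. Hence $V_j\phi_{j-1}$ is supported in $\{J_\ell\le C(N/\ell+M)\}$ for every $\ell$. Apply Proposition \ref{prop:nash} with $\ell=\min\{N,\lceil(N/E_j)^{1/3}\rceil\}$. Since $M\ge\log N$, we obtain
\begin{equation}\label{eq:cubic}
r_j:=y_j-C_2M\le CN^{2/3}E_j^{1/3}
\end{equation}
for a suitable constant $C_2$.

We have $\|\Gamma_{\phi_0}\|\le1$ and $\pi\ge(2\delta)^{4N}$. As $N\le T\le8n$, this gives $y_0\le C_3n$. If $r_n\le2C_3$ there is nothing to prove. Otherwise $\sum_jd_j\le C_3n$, so at least $n/2$ indices satisfy $d_j\le2C_3$. For these indices $E_j\le Cd_j$ and $r_{j-1}\le2r_j$, and \eqref{eq:cubic} yields
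\[
\frac1{r_j^2}-\frac1{r_{j-1}^2}\ge\frac{2d_j}{r_{j-1}^3}\ge\frac{d_j}{4r_j^3}\ge\frac c{N^2}.
\]
For the other indices the left hand side is non-negative. Summing, we get $r_n\le CN/\sqrt n$, which is the claim. \qed

\medskip

The rest of the section proves Proposition \ref{prop:nash}. Let $\mu=|v|^2$, and let $\bar\mu$ be the law of $(\eta,\xi)$ under $\mu$. Both $J_\ell(\eta)$ and $J_\ell(\xi)$ are at most $J$, $\mu$-almost surely. We call $(\eta_x,\xi_x)$ the \emph{colour} of $x$. For $B\in\cP_\ell$, let $n_{ij}=n_{ij}(B)$ be the number of sites of colour $(i,j)$ in $B$, and put
\[
X_B=\frac1{|B|}\sum_{i,j\in\{0,1\}}(n_{ij}-\pi_{ij}|B|)^2,\qquad \pi_{ij}=\rho^{i+j}(1-\rho)^{2-i-j}.
\]
Denote the relative entropy by $H(\cdot|\cdot)$. The proposition follows at once from the next three lemmas.

\begin{lemma}\label{lem:I}
We have $\log\|g\|^2\le H(\bar\mu|\nu\otimes\nu)+C\Xi$.
\end{lemma}

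\begin{lemma}\label{lem:II}
We have $H(\bar\mu|\nu\otimes\nu)\le C\big(\Xi+\log N+\sum_B\E_\mu X_B\big)$.
\end{lemma}

\begin{lemma}\label{lem:III}
We have $\sum_B\E_\mu X_B\le C\Xi$.
\end{lemma}

\subsection{Proof of Lemma \ref{lem:I}}
Let $\mathfrak m(\sigma)$ be the number of mixed blocks of $\cP_\ell$. A block that is not regular contributes at least $\delta^2\ell$ to $J_\ell(\eta)$. For the regular blocks we use Proposition \ref{prop:block} and $\ell e^{-c\ell}\le C$. Thus
\begin{equation}\label{eq:mixed}
\ell\,\E_\mu\mathfrak m\le C\Xi .
\end{equation}

On $\Sigma_\Delta$ the map $(\eta,\xi)\mapsto(\eta',\xi')$ is a bijection of $\Omega^2$. By the Cauchy--Schwarz inequality,
\[
\sum_{\sigma\in\Sigma_\Delta}|\Gamma_\chi(\sigma)|\le\E\|\chi\|^4\le1\qquad\text{for every }\Delta\subset\La .
\]
Choose $\Delta$ at random, independently in each block. With probability $1/3$ each, let $\Delta\cap B$ be empty, equal to $B$, or a uniformly chosen subset of $B$. A given word $\sigma$ belongs to $\Sigma_\Delta$ with probability at least $3^{-2N/\ell}4^{-\ell\mathfrak m(\sigma)}$. Since $|\Gamma_\chi|=\|g\|(\mu\pi)^{1/2}$, we conclude that
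\[
\|g\|\,\E_\mu\big[(\pi/\mu)^{1/2}4^{-\ell\mathfrak m}\big]\le3^{2N/\ell}.
\]
Jensen's inequality and \eqref{eq:mixed} give $\log\|g\|^2\le\E_\mu\log(\mu/\pi)+C\Xi$. It remains to note that $\mu(\sigma)\le\bar\mu(\eta,\xi)$. \qed

\subsection{Proof of Lemma \ref{lem:II}}
We use the logarithmic Sobolev inequality for the multislice \cite{FOW,S}, which extends a result of \cite{LY}. Let $\mathfrak u$ be the uniform measure on the colourings $\omega$ of a finite set $I$ in which the four colours occur prescribed numbers $k_{ij}\ge1$ of times. Then, with a universal constant $C$, every probability measure $\mathfrak q$ on these colourings satisfies
\begin{equation}\label{eq:LSI}
H(\mathfrak q|\mathfrak u)\le\frac C{|I|}\log\Big(\frac{|I|}{\min k_{ij}}\Big)\sum_{x,y\in I}\sum_\omega\Big(\sqrt{\mathfrak q(\tau_{x,y}\omega)}-\sqrt{\mathfrak q(\omega)}\Big)^2 .
\end{equation}

For a block $B$, let $I=I(B)$ be the union of $B$ and the next block on its right. For the last block let $I=B$. Condition $\bar\mu$ on the colours outside $I$ and on the vector $k=(k_{ij})$ of the colour counts in $I$. Let $\mathfrak q$ be the conditional law on $I$, and $\mathfrak u$ the uniform law with counts $k$. Their marginals on $B$ are denoted by $\mathfrak q_B,\mathfrak u_B$, and that of $\nu\otimes\nu$ by $\pi_B$. The conditioning includes all the blocks on the left of $B$. By the chain rule and the convexity of the relative entropy,
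\begin{equation}\label{eq:chain}
H(\bar\mu|\nu\otimes\nu)\le\sum_B\E_\mu H(\mathfrak q_B|\pi_B).
\end{equation}
Let $\mathfrak p_B$ be the product measure on $B$ with one-site law $k/|I|$. Since $H(\mathfrak q_B|\mathfrak u_B)\le H(\mathfrak q|\mathfrak u)$,
\begin{equation}\label{eq:three}
H(\mathfrak q_B|\pi_B)\le H(\mathfrak q|\mathfrak u)+\E_{\mathfrak q}\log\frac{\mathfrak u_B}{\mathfrak p_B}+\E_{\mathfrak q}\log\frac{\mathfrak p_B}{\pi_B}.
\end{equation}
We bound the three terms in turn.

\emph{First term.} If some $k_{ij}<\pi_{ij}|I|/2$, then $\sum_{B'\subset I}X_{B'}\ge c\ell$, while $H(\mathfrak q|\mathfrak u)\le|I|\log4$. Otherwise \eqref{eq:LSI} applies, with a bounded logarithm. The transpositions inside $I$ preserve the conditioning. The triangle inequality on the fibres of $\sigma\mapsto(\eta,\xi)$ gives
\[
\|\sqrt{\bar\mu}\circ\tau_{x,y}-\sqrt{\bar\mu}\|\le\|v\circ\tau_{x,y}-v\|.
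\]
Using Lemma \ref{lem:move}, we obtain
\[
\E_\mu H(\mathfrak q|\mathfrak u)\le C\ell^2\cD_I(v)+C\sum_{B'\subset I}\E_\mu X_{B'} .
\]

\emph{Second term.} This is the classical comparison of sampling with and without replacement. Let $\mathsf M_m$ be the multinomial law of $m$ trials with probabilities $k/|I|$. For a colouring of $B$ with counts $(n_{ij})$,
\[
\frac{\mathfrak u_B}{\mathfrak p_B}=\frac{\mathsf M_{|I\setminus B|}\big(k-(n_{ij})\big)}{\mathsf M_{|I|}(k)} .
\]
The law $\mathsf M_m$ is that of independent Poisson variables of means $mk_{ij}/|I|$, conditioned to have sum $m$. The atoms of a Poisson law of mean $\la$ are at most $C\la^{-1/2}$. If $\la\ge1$ is an integer, the atom at $\la$ is at least $c\la^{-1/2}$. With $\Theta=|I|^{1/2}\prod_{k_{ij}>0}k_{ij}^{-1/2}$, the denominator is therefore at least $c\Theta$.

If $B$ is not the last block, then $|I\setminus B|\ge|I|/2$ and the numerator is at most $C\Theta$. The second term of \eqref{eq:three} is then at most $C$. For the last block the numerator is at most $1$, and this term is at most $C\log N$.

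\emph{Third term.} By Gibbs' inequality and $\log r\le r-1$,
\[
\log\frac{\mathfrak p_B}{\pi_B}=\sum_{i,j}n_{ij}\log\frac{k_{ij}}{|I|\pi_{ij}}\le\sum_{i,j}n_{ij}\log\frac{n_{ij}}{|B|\pi_{ij}}\le CX_B .
\]

There are at most $2N/\ell$ blocks, and each bond lies in at most two of the intervals $I(B)$. Summing the three bounds in \eqref{eq:chain} proves the lemma. \qed

\subsection{Proof of Lemma \ref{lem:III}}
Fix a block $B$ and set
\[
Z=n_{11}-\frac{\eta(B)\xi(B)}{|B|}=\frac{n_{00}n_{11}-n_{10}n_{01}}{|B|}.
\]
Expressing the four counts through $\eta(B)$, $\xi(B)$ and $Z$, we find
\begin{equation}\label{eq:XZ}
|B|X_B\le C\big[(\eta(B)-\rho|B|)^2+(\xi(B)-\rho|B|)^2+Z^2\big].
\end{equation}
The first two terms are controlled by $J$. The quantity $Z$ is not conserved, and we control it by the operators $Q_{x,y}$. We claim that
\begin{equation}\label{eq:Z}
\E_\mu Z^2\le C|B|+C|B|^2w,\qquad\text{where }\ w=|B|\cD_B(v)+\mu[B\text{ mixed}].
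\end{equation}
The lemma follows from \eqref{eq:XZ}, \eqref{eq:Z} and \eqref{eq:mixed}.

Let $\#_i$ be the number of occurrences of the letter $i$ in $B$, and
\[
Y=\#_0\#_1-\#_a\#_{\bar a}-\#_b\#_{\bar b}.
\]
If $B$ is not mixed, then $Y=|B|Z$. In general $|Y-|B|Z|\le|B|^2$ and $|Z|\le|B|$. Hence
\begin{equation}\label{eq:YZ}
|B|\,\E_\mu Z^2\le\E_\mu[YZ]+|B|^3w .
\end{equation}
For $x\ne y$ in $B$ and a word $\zeta$ on the other sites, abbreviate
\[
v^0=v(01\zeta),\qquad v^a=v(a\bar a\zeta),\qquad v^b=v(b\bar b\zeta).
\]
We have $Z(a\bar a\zeta)=Z(b\bar b\zeta)=Z(01\zeta)-1=:Z_\zeta$. Therefore
\begin{equation}\label{eq:stein}
\E_\mu[YZ]=\E_\mu[\#_0\#_1]+\sum_{x\ne y}\sum_\zeta Z_\zeta\big(|v^0|^2-|v^a|^2-|v^b|^2\big).
\end{equation}
Since $Q_{x,y}v=v^0-v^a-v^b$,
\[
\big||v^0|^2-|v^a|^2-|v^b|^2\big|\le|Q_{x,y}v|\,\big(|v^0|+|v^a|+|v^b|\big)+2|v^a||v^b| .
\]

Suppose first that all the letters of $\zeta$ in $B$ are $0$ or $1$. Then each of the words $a\bar a\zeta$, $b\bar b\zeta$ determines $(x,y)$. Using $2|v^a||v^b|\le|v^a|^2+|v^b|^2$, we see that all such products together contribute at most $|B|$ to \eqref{eq:stein}.

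For any other $\zeta$, the block $B$ is mixed for at least one of the words $a\bar a\zeta$, $b\bar b\zeta$. Thus, for fixed $x,y$, each remaining product has one factor which is either $|Q_{x,y}v|$ or the modulus of $v$ at a word for which $B$ is mixed. By Lemma \ref{lem:move}, this factor has $\ell^2$ norm at most $Cw^{1/2}$ as a function of $\zeta$. The other factor, multiplied by $|Z_\zeta|$, has norm at most $C(\E_\mu Z^2+1)^{1/2}$. We arrive at
\[
\E_\mu[YZ]\le2|B|^2+C|B|^2w^{1/2}(\E_\mu Z^2+1)^{1/2}.
\]
Inserting this in \eqref{eq:YZ} and using Young's inequality proves \eqref{eq:Z}. \qed

\medskip

This completes the proofs of Theorems \ref{thm:typical} and \ref{thm:bulk}, up to Proposition \ref{prop:sep}.

\section{Proof of Theorem \ref{thm:edge}}\label{sec:edge}

If $N\le3\delta^{-1}\sqrt t$, then $N\le3\delta^{-1}\sqrt T$, and the claim follows from $\la_1(t)\ge2^{-N}$. We assume from now on that $N>3\delta^{-1}\sqrt t$, so that $T=t$, and that $t$ is large. Put
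\[
W=\lceil\sqrt t\,\rceil,\qquad r=\lceil t^{1/4}\rceil .
\]

\subsection{A negative moment inequality}
Inverse moments were used in \cite{M} to study individual realizations of the quantum exclusion process, through a determinantal formula. For the interacting gates we have the following inequality, in which $1/0=\infty$ and $\mathsf E_x$ is as in \eqref{eq:onecopy}.

\begin{lemma}\label{lem:neg}
Let $h\ge0$ be a function on $\Omega$, let $\chi$ be a fixed vector, and let $u$ be a gate on $\{x,x+1\}$. Then
\begin{equation}\label{eq:neg}
\E\|hu\chi\|^{-1}\le\|(\mathsf E_xh)\chi\|^{-1}.
\end{equation}
Suppose moreover that $h=h^-h^+$, where $h^\pm\ge0$ depends only on the sites of $\La_\pm$. If $x=0$, suppose also that $h$ vanishes unless $\eta_0=\eta_1=0$. Then \eqref{eq:neg} holds with $\|\cdot\|_\infty$ on both sides.
\end{lemma}

\begin{proof}
The gate preserves the span of each orbit $O$ of $\tau_x$ in $\Omega$. Let $\chi_O$ be the restriction of $\chi$ to $O$, and put $A_O=\|hu\chi_O\|^2$ and $a_O=\|(\mathsf E_xh)\chi_O\|^2$. We discard the orbits with $a_O=0$.

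If $O$ is a single point, then $A_O=a_O$. Otherwise let $h_1,h_2$ be the values of $h$ on $O$. The vector $u\chi_O$ is uniform on a sphere of $\mathbb C^2$, so
\[
\E A_O^{-1/2}=\frac1{\|\chi_O\|}\int_0^1\frac{ds}{\sqrt{sh_1^2+(1-s)h_2^2}}=\frac2{\|\chi_O\|(h_1+h_2)}=a_O^{-1/2}.
\]
With $\bar a=\sum_Oa_O$, convexity gives
\[
\Big(\sum_OA_O/\bar a\Big)^{-1/2}\le\sum_O\frac{a_O}{\bar a}\,(A_O/a_O)^{-1/2}.
\]
Taking expectations proves \eqref{eq:neg}.

For the second assertion, suppose that the bond lies in $\La_-$. Choose a unit vector $f$ on the right half at which the matrix $(\mathsf E_xh)\chi$ attains its norm. Then $\|hu\chi\|_\infty\ge\|h^-u\chi'\|$, where $\chi'=(h^+\chi)f$ is a fixed vector on the left half. Apply \eqref{eq:neg} to $\chi'$. A bond in $\La_+$ is treated symmetrically. If $x=0$, then $hu\chi=u_0h\chi$ with $|u_0|=1$, and $\mathsf E_0h=h$.
\end{proof}

\subsection{A subsolution vanishing at the cut}
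Let $\varphi(y)=0$ for $y\le0$, $\varphi(y)=\sin\frac{\pi y}{2W}$ for $0\le y\le W$, and $\varphi(y)=1$ for $y\ge W$. In this section $\pi$ is the usual constant.

Consider a configuration on $\La_+$ with particles at $x_1<x_2<\dots$. Given a time $s$, let $b_j\in\{x_j-1,x_j\}$ have the parity of $s+1$, so that $\{b_j,b_j+1\}$ is the next bond of the $j$-th particle. Put $y_j=b_j-j$ and
\[
h_s^+=\one_{\{\La_+\text{ contains at least }W+1\text{ holes}\}}\prod_j\varphi(y_j).
\]
Note that $y_j$ equals the number of holes in $[1,x_j]$, or that number minus one. If $h_s^+>0$, then $b_1\ge2$ and the site $1$ is empty. Define $h_s^-$ by the reflection $x\mapsto1-x$, which preserves each layer, and let $h_s=h_s^-h_s^+$.

\begin{lemma}\label{lem:sub}
Let $\mathsf E^\pm_s$ be the product of the $\mathsf E_x$ over the bonds of the layer $s$ contained in $\La_\pm$. Then
\[
\mathsf E^\pm_{s+1}h^\pm_{s+1}\ge e^{-C/W}h_s^\pm .
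\]
\end{lemma}

\begin{proof}
Start from a configuration with $h_s^+>0$ and perform the random exchanges of the layer $s+1$ inside $\La_+$. The number of holes is conserved. There are three cases.

If the particles $j,j+1$ share a bond, then $b_j$ decreases by one and $b_{j+1}$ increases by one. The values $y_j,y_{j+1}$ are interchanged, so the product $\varphi(y_j)\varphi(y_{j+1})$ is unchanged.

If $b_j=N$, the particle has no gate and $y_j$ decreases by one. In this case $y_j$ was the total number of holes, so $\varphi(y_j)=1$ before and after the step.

Every other particle is alone in its bond. Its $y_j$ changes by $\pm1$ with equal probabilities, independently of the rest. On average, $\varphi(y_j)$ is multiplied by at least $\cos\frac\pi{2W}$ if $1\le y_j\le W$, and by $1$ if $y_j>W$.

If two successive lone particles $j<j'$ are separated by $k$ full bonds, then $j'-j=2k+1$ and $b_{j'}-b_j\ge2k+2$. Hence $y_{j'}>y_j$, and at most $W$ lone particles have $y_j\le W$. Finally, $(\cos\frac\pi{2W})^W\ge e^{-C/W}$.
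\end{proof}

\subsection{The end of the proof}
Multiplication by a function of one half, with values in $[0,1]$, does not increase $\|\cdot\|_\infty$. Apply Lemma \ref{lem:neg} to the gates of one layer, one at a time, and then Lemma \ref{lem:sub}. We get
\[
\E\big[\|h_{s+1}\psi_{s+1}\|_\infty^{-1}\,\big|\,\psi_0,\dots,\psi_s\big]\le e^{C/W}\|h_s\psi_s\|_\infty^{-1}.
\]
We use this for $2r\le s<t$. The matrix $h_{2r}\psi_{2r}$ has rank at most $4^{2r}$, so $\|h_{2r}\psi_{2r}\|_\infty\ge4^{-r}\|h_{2r}\psi_{2r}\|$. For the first $2r$ layers we use \eqref{eq:neg}. As $\la_1(t)^{1/2}\ge\|h_t\psi_t\|_\infty$, this yields
\begin{equation}\label{eq:negmoment}
\E\big[\la_1(t)^{-1/2}\,\big|\,\psi_0\big]\le e^{CW}\|\bar h\psi_0\|^{-1},\qquad \bar h(\eta):=\E\big[h_{2r}(\eta^{2r})\,\big|\,\eta^0=\eta\big].
\end{equation}

Let $\mathcal O$ be the set of configurations for which $[1,x]$ and $[1-x,0]$ are regular for all $r\le x\le N$. We claim that $\bar h\ge e^{-CW}$ on $\mathcal O$.

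For $\eta\in\mathcal O$, each of the intervals $[1,r]$ and $[1-r,0]$ contains at least two holes. Within $2r$ layers they can be brought to the sites $1,2$ and $0,-1$, one after the other, by exchanges inside these intervals. Prescribe these exchanges, and forbid all other exchanges on the bonds that meet $[1-r,r]$. This event has probability at least $2^{-2r(r+1)}\ge e^{-CW}$.

On this event each half keeps at least $\delta N\ge W+1$ holes. For $x\ge r$, the interval $[1,x]$ keeps at least $\delta x-2r$ holes. Hence, at time $2r$, a particle at any $x\in\La_+$ has $y_j\ge\max\{1,\delta x-2r-1\}$. Since $\varphi(y)\ge\min\{y/W,1\}$,
\[
-\log h_{2r}^+\le\sum_{x\ge1}\log_+\frac W{\max\{1,\delta x-2r-1\}}\le C(r\log W+W)\le CW .
\]
The same holds on the left, and the claim follows.

By \eqref{eq:reg} below, $\E\|\one_{\mathcal O^c}\psi_0\|^2=\bbP[\eta^0\notin\mathcal O]\le Ce^{-cr}$. Outside an event of probability $Ce^{-cr}$ we thus have $\|\one_{\mathcal O}\psi_0\|^2\ge1/2$, and the right hand side of \eqref{eq:negmoment} is at most $e^{CW}$. Markov's inequality ends the proof of Theorem \ref{thm:edge}. \qed

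\appendix

\section{Estimates for the exclusion process}\label{app:sep}

\subsection{Concentration at several times}
For a real function $f$ on $\La$, let $\mathsf m_xf$ be obtained by replacing $f_x$ and $f_{x+1}$ by their average. This is an orthogonal projection of $\ell^2(\La)$. Let $\mathsf m^{(s)}$ be the product of these projections over the layer $s$. Then $\mathsf m_{s,s'}=\mathsf m^{(s+1)}\cdots\mathsf m^{(s')}$ is the transition matrix of a single particle from time $s$ to time $s'$.

\begin{lemma}\label{lem:conc}
Let $f^0,\dots,f^t$ be real functions on $\La$, and
\[
X=\sum_s\langle f^s,\eta^s-\E\eta^s\rangle,\qquad 
\mathcal V=\sum_s\|f^s\|^2+2\sum_{s<s'}\langle f^s,\mathsf m_{s,s'}f^{s'}\rangle .
\]
Then $\E e^X\le e^{\mathcal V/4}$. Consequently $\bbP[X\ge y]\le e^{-y^2/\mathcal V}$ for $y>0$.
\end{lemma}

\begin{proof}
Let $\eta'$ be obtained from a fixed $\eta$ by one random exchange on $\{x,x+1\}$. For any $F$, the difference $\langle F,\eta'\rangle-\langle\mathsf m_xF,\eta\rangle$ is symmetric and bounded by $|F_x-F_{x+1}|/2$. Its exponential moment is therefore at most
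\[
\exp\{(F_x-F_{x+1})^2/8\}=\exp\{(\|F\|^2-\|\mathsf m_xF\|^2)/4\}.
\]
Define $F^t=f^t$ and $F^s=f^s+\mathsf m^{(s+1)}F^{s+1}$. Integrate the layers backwards in time, and use Hoeffding's inequality for $\eta^0$. We get
\[
4\log\E e^X\le\|F^0\|^2+\sum_{s\ge1}\big(\|F^s\|^2-\|\mathsf m^{(s)}F^s\|^2\big)=\sum_{s\ge0}\big(\|F^s\|^2-\|F^s-f^s\|^2\big)=\mathcal V .
\]
The tail bound follows by scaling the $f^s$ and using Markov's inequality.
\end{proof}

\begin{lemma}\label{lem:kernel}
For every interval $I$ and every $s$, we have $|\E\eta^s(I)-\rho|I||\le K\sqrt{|I|}$. If $1\le s'-s\le N^2$, the entries of $\mathsf m_{s,s'}$ are at most $C/\sqrt{s'-s}$.
\end{lemma}

\begin{proof}
The first bound holds at time zero by \eqref{eq:hom}. A single random exchange affects $\E\eta(I)-\rho|I|$ only if its bond crosses an end of $I$. In that case it replaces this quantity by its average over two intervals, of lengths $|I|-1$ and $|I|+1$. The bound is preserved by the concavity of the square root.

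On $\bbZ$, the left ends of the successive bonds of one particle form a simple random walk. The motion in $\La$ is the image of the motion in $\bbZ$ under folding at $N+\frac12$ and $-N+\frac12$, since these reflections preserve the layers. The preimage of a site consists of two progressions of step $4N$. By the unimodality of the binomial law, its probability is at most $C/\sqrt{s'-s}+C/N$.
\end{proof}

Taking a single function $\pm\one_I$ in Lemma \ref{lem:conc}, and using Lemma \ref{lem:kernel}, we obtain
\begin{equation}\label{eq:reg}
\bbP[I\text{ is not regular for }\eta^s]\le Ce^{-c|I|}.
\end{equation}

\subsection{Proof of Proposition \ref{prop:sep}}
Fix $s$ and $\ell$, and let $Y_B=(\eta^s(B)-\E\eta^s(B))/\sqrt{|B|}$ for $B\in\cP_\ell$. Lemma \ref{lem:conc} gives $\E\exp(\sum_B\vartheta_BY_B)\le\exp(\sum_B\vartheta_B^2/4)$. Integrating over independent standard Gaussian variables $\vartheta_B$, we get
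\[
\E\exp\Big(\frac12\sum_BY_B^2\Big)\le2^{|\cP_\ell|/2}.
\]
Thus $\sum_BY_B^2\le|\cP_\ell|+2M$ outside an event of probability $e^{-M}$. By Lemma \ref{lem:kernel}, $J_\ell(\eta^s)\le2\sum_BY_B^2+2K^2|\cP_\ell|$. Hence
\begin{equation}\label{eq:A}
\bbP[\eta^{s_j}\notin\cA\text{ for some }j\le n]\le T^2e^{-\eps\sqrt T}.
\end{equation}

Suppose next that $\eta^{s_j}\notin\cG$ for more than $\theta n$ indices $j>n$. Put
\[
k=\lceil\sqrt T/L\rceil,\qquad D=\lfloor\theta n/k\rfloor .
\]
For large $T$ we have $\sqrt T\le kL\le3\sqrt T$ and $D\ge c\theta T/k$. Select every $D$-th of these indices. We obtain times $t_1<\dots<t_k$ with gaps at least $D$, and blocks $B_i\in\cP_L$ such that $B_i$ is not regular at time $t_i$. By Lemma \ref{lem:kernel}, and because $L$ is large, there are signs $\iota_i\in\{-1,1\}$ such that
\begin{equation}\label{eq:dev}
\sum_{i=1}^k\iota_i\big(\eta^{t_i}(B_i)-\E\eta^{t_i}(B_i)\big)\ge\frac{\delta kL}2 .
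\end{equation}

Fix the times, blocks and signs, and apply Lemma \ref{lem:conc} with $f^{t_i}=\iota_i\one_{B_i}$. Since $t_k-t_1\le T\le N^2$, Lemma \ref{lem:kernel} gives
\[
\mathcal V\le2kL+CL^2\sum_{i<i'}\frac1{\sqrt{D(i'-i)}}\le2kL+\frac{C(kL)^2}{\sqrt{\theta T}}\le\frac{CkL}{\sqrt\theta}.
\]
The probability of \eqref{eq:dev} is therefore at most $e^{-c\sqrt\theta kL}$. There are at most $(4nN)^k\le T^{2k}$ choices of times, blocks and signs. If $\beta\ge4/(c\sqrt\theta)$, the union bound gives at most $e^{-c\sqrt\theta kL/2}\le e^{-c\sqrt{\theta T}/2}$. Together with \eqref{eq:A}, this proves the proposition. \qed

\section{Proof of Corollary \ref{cor}}\label{app:cor}

In proving \eqref{eq:cor} we may assume that $T$ is large. The upper bound follows from $S_\alpha\le\alpha'S_\infty$, Theorem \ref{thm:edge} and \eqref{eq:rank}.

For the lower bound, let $c$ be the constant of Theorem \ref{thm:bulk}. Outside an event of probability $Ce^{-c\sqrt T/2}$, the sum of the $\la_j$ with $j\le e^{cR}$ is at most $e^{-c\sqrt T/2}$. The remaining eigenvalues satisfy $\la_j\le1/j\le e^{-cR}$. If $1<\alpha<\infty$ and $\alpha'\sqrt T\le R$, then
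\[
\sum_j\la_j^\alpha\le e^{-c\alpha\sqrt T/2}+e^{-c(\alpha-1)R}\le e^{-c\alpha\sqrt T/4},
\]
that is, $S_\alpha\ge c\alpha'\sqrt T/4$. This bound also holds for $\alpha=\infty$.

Since $R\ge\sqrt T$, there is $\alpha_*\in(1,\infty]$ with $\alpha_*'\sqrt T=R$. The entropy is non-increasing in $\alpha$, so $S_\alpha\ge S_{\alpha_*}\ge cR/4$ for $1\le\alpha\le\alpha_*$. Altogether,
\[
S_\alpha\ge\frac c4\min\{\alpha'\sqrt T,R\}\qquad\text{for all }\alpha\in[1,\infty].
\]
If $T=t$, this minimum is the one in \eqref{eq:cor}. If $T=N^2$, it equals $N$. This proves \eqref{eq:cor}, and the almost sure statement follows from the Borel--Cantelli lemma.

Finally, $\la_1^2\le e^{-S_2}\le\la_1$. Hence \eqref{eq:purity} follows from the two theorems for large $T$, and from \eqref{eq:rank} for bounded $T$. \qed

\begin{thebibliography}{SIWGG26}

\bibitem[AAV16]{AAV} A. Anshu, I. Arad, T. Vidick, \emph{Simple proof of the detectability lemma and spectral gap amplification}, Phys. Rev. B \textbf{93} (2016), 205142.

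\bibitem[FOW22]{FOW} Y. Filmus, R. O'Donnell, X. Wu, \emph{Log-Sobolev inequality for the multislice, with applications}, Electron. J. Probab. \textbf{27} (2022), no. 33, 1--30.

\bibitem[HFCL23]{HFCL} S. N. Hearth, M. O. Flynn, A. Chandran, C. R. Laumann, \emph{Unitary $k$-designs from random number-conserving quantum circuits}, arXiv:2306.01035.

\bibitem[Hua19]{H19} Y. Huang, \emph{Dynamics of R\'enyi entanglement entropy in local quantum circuits with charge conservation}, arXiv:1902.00977.

\bibitem[Hua20]{H20} Y. Huang, \emph{Dynamics of R\'enyi entanglement entropy in diffusive qudit systems}, IOP SciNotes \textbf{1} (2020), 035205.

\bibitem[KOV89]{KOV} C. Kipnis, S. Olla, S. R. S. Varadhan, \emph{Hydrodynamics and large deviation for simple exclusion processes}, Comm. Pure Appl. Math. \textbf{42} (1989), 115--137.

\bibitem[KRPS18]{KRPS} C. W. von Keyserlingk, T. Rakovszky, F. Pollmann, S. L. Sondhi, \emph{Operator hydrodynamics, OTOCs, and entanglement growth in systems without conservation laws}, Phys. Rev. X \textbf{8} (2018), 021013.

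\bibitem[KVH18]{KVH} V. Khemani, A. Vishwanath, D. A. Huse, \emph{Operator spreading and the emergence of dissipative hydrodynamics under unitary evolution with conservation laws}, Phys. Rev. X \textbf{8} (2018), 031057.

\bibitem[LM26]{LM} M. Lastres, S. Moudgalya, \emph{Geometry of noisy quantum many-body dynamics with continuous symmetries: entanglement and correlations}, arXiv:2608.11297.

\bibitem[LY98]{LY} T.-Y. Lee, H.-T. Yau, \emph{Logarithmic Sobolev inequality for some models of random walks}, Ann. Probab. \textbf{26} (1998), 1855--1873.

\bibitem[McC26]{M} E. McCulloch, \emph{Typicality of entanglement growth and transport fluctuations in quantum symmetric exclusion processes}, arXiv:2610.36048.

\bibitem[Nas58]{Nash} J. Nash, \emph{Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math. \textbf{80} (1958), 931--954.

\bibitem[NRVH17]{NRVH} A. Nahum, J. Ruhman, S. Vijay, J. Haah, \emph{Quantum entanglement growth under random unitary dynamics}, Phys. Rev. X \textbf{7} (2017), 031016.

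\bibitem[NVH18]{NVH} A. Nahum, S. Vijay, J. Haah, \emph{Operator spreading in random unitary circuits}, Phys. Rev. X \textbf{8} (2018), 021014.

\bibitem[RPK18]{RPK18} T. Rakovszky, F. Pollmann, C. W. von Keyserlingk, \emph{Diffusive hydrodynamics of out-of-time-ordered correlators with charge conservation}, Phys. Rev. X \textbf{8} (2018), 031058.

\bibitem[RPK19]{RPK19} T. Rakovszky, F. Pollmann, C. W. von Keyserlingk, \emph{Sub-ballistic growth of R\'enyi entropies due to diffusion}, Phys. Rev. Lett. \textbf{122} (2019), 250602.

\bibitem[Sal21]{S} J. Salez, \emph{A sharp log-Sobolev inequality for the multislice}, Ann. H. Lebesgue \textbf{4} (2021), 1143--1161.

\bibitem[SIWGG26]{SIWGG} L. Shou, J. T. Iosue, Y.-X. Wang, V. Galitski, A. V. Gorshkov, \emph{Depth dependence of entanglement and circuit complexity in random linear optical networks}, arXiv:2604.14277.

\bibitem[Yad26]{Y} T. Yada, \emph{Optimal scaling of unitary design formation in $U(1)$-symmetric random circuits: a bottleneck slower than charge transport}, arXiv:2609.39458.

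\bibitem[ZL20]{ZL} T. Zhou, A. W. W. Ludwig, \emph{Diffusive scaling of R\'enyi entanglement entropy}, Phys. Rev. Research \textbf{2} (2020), 033020.

\bibitem[\v Zni20]{Z} M. \v Znidari\v c, \emph{Entanglement growth in diffusive systems}, Commun. Phys. \textbf{3} (2020), 100.

\end{thebibliography}

\end{document}
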